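\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Typical convex domains determined by their spectrum]{Typical convex planar domains are determined by their Dirichlet spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Turiel and Viruel make a flow rigid by planting in it a dense family of labelled chains, which no symmetry can confuse. Here this strategy is applied to Kac's inverse spectral problem. We show that a convex polygon whose exterior angles are small and pairwise different, and whose sides have comparable and pairwise different lengths, is determined by its Dirichlet spectrum {\em among all convex planar domains}.

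As a consequence, the convex planar domains that are determined in this way form a dense $G_\delta$ set for the Hausdorff distance: one can hear the shape of a typical convex drum.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}

Whether a planar domain can be recovered from the eigenvalues of its Dirichlet Laplacian is a classical question, made famous by Kac \cite{KA}. In general it cannot \cite{GWW}, and in dimension at least four convexity does not help \cite{GW}. These counterexamples are very special. It is therefore natural to ask whether a {\em typical} domain is determined by its spectrum, as Wolpert proved for flat tori and for closed hyperbolic surfaces \cite{WO1,WO2}, two cases with finitely many parameters.

The positive results for planar domains concern particular shapes (see \cite{DH} for a survey). Discs \cite{KA}, certain ovals \cite{WA} and ellipses of small eccentricity \cite{HZ} are determined among smooth domains. Triangles are determined among triangles \cite{DU,GM}, non-obtuse trapezoids among non-obtuse trapezoids \cite{HLR}, and semi-regular polygons among convex piecewise smooth domains \cite{EG}. Zelditch \cite{ZE} proved that generic analytic domains with a mirror symmetry are determined within that class. None of these families is dense among convex domains and, as far as we know, no dense family of spectrally determined convex domains was available. Here the question is settled for convex planar domains, with no assumption of symmetry or regularity.

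Let $\K$ be the space of non-empty bounded open convex subsets of $\RR^2$, with the Hausdorff distance between closures. It is locally compact, hence a Baire space. We call $\Omega\in\K$ {\em audible} if every $\Omega'\in\K$ with the same Dirichlet eigenvalues, counted with multiplicity, is congruent to $\Omega$.

\begin{theorem}\label{mainth}
The audible domains form a dense $G_\delta$ subset of $\K$.
\end{theorem}

Density comes from an explicit family of polygons.

\begin{theorem}\label{polyth}
There exists $\theta_0>0$ such that every convex polygon with the following two properties is audible:
\begin{enumerate}[label={\rm (\alph{*})}]
\item\label{mk-a} Its sides have pairwise different lengths, and the longest one is less than $3/2$ times the shortest one.
\item\label{mk-b} Its exterior angles are pairwise different and do not exceed $\theta_0$.
\end{enumerate}
\end{theorem}

The strictly convex domains with $C^1$ boundary form a residual subset of $\K$ \cite{KL,GR}. Thus Theorem \ref{mainth} also produces examples without corners.

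\begin{corollary}\label{mainco}
Every convex planar domain is a limit of audible strictly convex domains with $C^1$ boundary.
\end{corollary}

The strategy comes from the work of Turiel and Viruel \cite{TV} on the automorphisms of a flow. They introduce singular points, called rivets, that cut a dense family of trajectories into chains of links, and they give the chains different labels. An automorphism has to respect the labels, so it is known on each piece; what the pieces have in common then forces the local answers to agree. We treat the boundary of a domain in the same way, turning it into a closed chain of straight links joined at corners. The lengths label the links and the angles label the rivets. We prove that the spectrum recognizes each link together with its two rivets. Since no label is repeated, the chain can be put together in just one way. Only this strategy is taken from \cite{TV}; the analysis is of a different nature.

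\begin{remark}\label{mainre}
Several ingredients have antecedents. The probabilistic formula for the heat trace goes back to Kac, and its relation with the convex hull of the Brownian bridge was exploited by Goldman \cite{GO}. Lemma \ref{lem-third} belongs to the circle of ideas of Matheron \cite{MA} on erosions. Heat invariants were used to recognize polygons in \cite{EG}, and orbits diffracted at corners were studied in \cite{DU,HI,HLR}. Proposition \ref{pro-link} computes the first term of a multiple reflection series, of the kind used for loop measures in \cite{DB} and for Casimir forces between wedges in \cite{MR}. Everything we need from this list is proved below.

Two limits of Theorem \ref{mainth} should be noted. The competing domain is assumed to be convex. Moreover the domains with $C^\infty$ boundary form a meagre subset of $\K$ \cite{GR}, so the theorem does not answer the corresponding question for the $C^\infty$ topology.
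\end{remark}

\noindent\textbf{Terminology:} A domain is an element of $\K$, polygons are convex, and the spectrum is the Dirichlet one. We write $|\Omega|$ for the area and $|\partial\Omega|$ for the perimeter. Brownian motion has generator $\Delta$. The letters $C$ and $c$ denote positive constants that may depend on the domains under study. For the basic facts on convex sets we refer to \cite{SC}.

\section{Some preliminary notions}\label{sec-2}

The sides of a polygon $P$ will be called {\em links} and its vertices {\em rivets}. Links are numbered cyclically. The link $j$ has length $\ell_j$ and outer unit normal $u_j$, and $P$ is the intersection of the half-planes $H_j=\{x\colon x\cdot u_j<h_j\}$. We denote by $\theta_j\in(0,\pi)$ the exterior angle at the rivet between the links $j$ and $j+1$, so that $\sum\theta_j=2\pi$. A polygon satisfying \ref{mk-a} and \ref{mk-b} of Theorem \ref{polyth} is said to be {\em marked}.

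Given numbers $g=(g_j)$, the consecutive intersections of the lines $x\cdot u_j=g_j$ define a closed polygonal line. Its signed side lengths $s_j(g)$ are linear in $g$. Its signed area $V(g)=\frac12\sum g_js_j(g)$ is a quadratic form, and $\partial V/\partial g_j=s_j(g)$. If no $s_j(g)$ is negative, this line bounds the set $\bigcap\{x\cdot u_j\leq g_j\}$. In particular, let $L$ be a compact convex set and let $h_L=(\max_{x\in L}x\cdot u_j)_j$. Then $s_j(h_L)\geq0$, and $V(h_L)$ is the area of the polygon circumscribed about $L$ with normals $u_j$.

The {\em erosion} of a domain $\Omega$ by $L$ is the open convex set
$$\Omega\ominus L=\{x\colon x+L\subset\Omega\}.$$
For a polygon, $P\ominus L=\bigcap\{x\cdot u_j<(h-h_L)_j\}$. Eroding a convex subset of $\Omega$ by a disc of radius $\varepsilon$ removes an area of at most $\varepsilon|\partial\Omega|$. Hence $|\Omega\ominus L|$ is a Lipschitz function of $L$ for the Hausdorff distance.

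Let $\beta\colon[0,1]\to\RR^2$ be the Brownian bridge from the origin to itself, and let $K$ be the convex hull of its image. We denote by $\nu_t$ the measure on loops of duration $t$ obtained from $x+\sqrt t\,\beta(\cdot/t)$ by giving $x$ the distribution $dx/(4\pi t)$. By the Feynman--Kac formula, the heat trace $Z_\Omega(t)=\sum e^{-\lambda_nt}$ is the $\nu_t$-measure of the loops contained in $\Omega$. As $\Omega$ is convex, this reads
\begin{equation}\label{eq-FK}
Z_\Omega(t)=\frac1{4\pi t}\,\EE\,\big|\Omega\ominus\sqrt t\,K\big|.
\end{equation}
Letting $t\to0$, we see that the spectrum determines the area.

Three known results will be used.

\begin{enumerate}[label={\rm (F.\arabic{*})}]
\item\label{F1} (van den Berg and Srisatkunarajah \cite{BS}.) For a polygon $P$,
$$Z_P(t)=\frac{|P|}{4\pi t}-\frac{|\partial P|}{8\sqrt{\pi t}}
+\sum_j\frac{\pi^2-(\pi-\theta_j)^2}{24\pi(\pi-\theta_j)}+\widetilde Z_P(t),$$
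where $\widetilde Z_P(t)=O(e^{-c/t})$ as $t\to0$. The constant term equals
$$\frac16+\frac1{24\pi}\sum_j\frac{\theta_j^2}{\pi-\theta_j}.$$

\item\label{F2} (Schilder's theorem and the contraction principle \cite[Theorems 5.2.3 and 4.2.1]{DZ}.) As $t\to0$, the loops $\sqrt t\,\beta$ satisfy the large deviation principle for the uniform topology, with speed $1/t$ and rate $\frac14\int_0^1|\gamma'|^2$.

\item\label{F3} (See \cite[Theorem A.2.2]{SI}.) If $f$ is bounded and measurable on $[0,\infty)$ and $\int_0^\infty f(\sigma)e^{-k\sigma}d\sigma=O(e^{-ak})$ as $k\to+\infty$, then $f=0$ almost everywhere on $[0,a]$.
\end{enumerate}

The rate of a loop of length $2d$ is at least $d^2$, with equality if its speed is constant. Besides, $\diam K$ has finite moments of every order. So \ref{F2} and H\"older's inequality give the following estimate. If $\mathcal C$ is a closed set of loops, all of length at least $2d$, and $0<d'<d$, then
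\begin{equation}\label{eq-LD}
\EE\Big[\frac1t+(\diam K)^2\,;\ \sqrt t\,\beta\in\mathcal C\Big]\leq Ce^{-d'^2/t}\qquad\text{for all }t>0.
\end{equation}
We shall also use that, for $d>0$,
\begin{equation}\label{eq-K0}
\int_0^\infty e^{-d^2/t-k^2t}\,\frac{dt}t=O(e^{-2dk})\qquad\text{as }k\to+\infty.
\end{equation}

Finally, for $0<\theta<\pi/2$ set
\begin{equation}\label{eq-R}
\rho_\theta(\mu)=\frac{\sinh\theta\mu}{\sinh(\pi-\theta)\mu},\qquad
R_\theta(\xi,\eta)=\frac2\pi\int_0^\infty\rho_\theta(\mu)\sin\mu\xi\,\sin\mu\eta\,d\mu,
\end{equation}
and
$$m_n(\theta)=\int_0^\infty\mu^n\rho_\theta(\mu)\,d\mu,\qquad b(\theta)=\frac{m_4(\theta)}{m_2(\theta)}.$$
The function $\rho_\theta$ is positive and decays exponentially. Hence $m_n(\theta)>0$, and $R_\theta$ is smooth, bounded, symmetric and odd in each variable. By Lemma \ref{leA-2} there is $\theta_1\in(0,1/10)$ such that, for $\theta,\theta'\in(0,\theta_1]$, the numbers $m_2(\theta)m_2(\theta')$ and $b(\theta)+b(\theta')$ determine the unordered pair $\{\theta,\theta'\}$. We fix $\theta_1$ and then choose $\theta_0\in(0,\theta_1)$ with
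\begin{equation}\label{eq-theta0}
\frac{2\pi^2\theta_0}{\pi-\theta_0}\leq\theta_1^2.
\end{equation}

\section{The polygonal case}\label{sec-3}

In this section we prove Theorem \ref{polyth} under the additional assumption that the competing domain is a polygon.

There are four steps. First the heat trace is split into contributions of individual links. Next the contribution of a link is computed. In the third step we find a singularity of this contribution that records the length of the link and the angles at its rivets. The last step reassembles the chain.

\subsection{Splitting the heat trace along the chain}\label{sec-3.1}
Let $P$ be a polygon whose exterior angles do not exceed $\theta_1$ and whose links have length at least $\ell$. For a compact convex set $L$, put
$$T_j(L)=\{x\colon x+L\subset H_j,\quad x+L\not\subset H_{j-1},\quad x+L\not\subset H_{j+1}\}.$$
Write $d_j=s_j(h_L)$ and $a_j=s_j(h-h_L)=\ell_j-d_j$. If $a_j\geq0$ the set $T_j(L)$ is empty. If $a_j<0$ it is a triangle with base $|a_j|$ and base angles $\theta_{j-1}$ and $\theta_j$.

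\begin{lemma}\label{lem-split}
One has $|T_j(L)|\leq C(\diam L)^2$. If $\diam L\leq 9\ell/5$, then
$$|P\ominus L|=V(h-h_L)+\sum_j|T_j(L)|.$$
\end{lemma}

\begin{proof}
Each side of the polygon circumscribed about $L$ contains a point $p_j$ of $L$. The boundary arc from $p_{j-2}$ to $p_{j+2}$ contains the sides $j-1$, $j$ and $j+1$, and its direction varies by at most $4\theta_1$. Projecting it on the direction of the side $j$, and using $\cos4\theta_1>9/10$, we get
$$d_{j-1}+d_j+d_{j+1}\leq\frac{\diam L}{\cos4\theta_1}.$$
This gives the first assertion. If $\diam L\leq9\ell/5$, it also gives $d_{j-1}+d_j+d_{j+1}<2\ell$. Therefore at most one out of three consecutive numbers $a_j$ is negative, and $a_j<0$ implies $a_{j\pm1}>|a_j|$.

Suppose $a_j<0$. The sides $j-1$ and $j+1$ of the polygonal line defined by $h-h_L$ then cross at the apex of $T_j(L)$, because the base of this obtuse triangle is its longest side. Between its two passages through the apex, the line runs once around $T_j(L)$ in the negative sense. Delete all these small loops; no side is involved in two of them.

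The resulting closed line has non-negative side lengths, so it bounds the intersection of the half-planes that remain. Each deleted half-plane contains the corresponding apex, and its normal lies between the normals of the two sides meeting there. Hence it is redundant, and the new line bounds $P\ominus L$. Each deletion has increased the signed area by $|T_j(L)|$.
\end{proof}

Let $W_j(t)=(4\pi t)^{-1}\EE|T_j(\sqrt t\,K)|$. This is the $\nu_t$-measure of the loops that stay in $H_j$ and leave both $H_{j-1}$ and $H_{j+1}$. Such loops have diameter at least $\ell_j$, so $W_j(t)\leq Ce^{-c/t}$ by \eqref{eq-LD}.

\begin{corollary}\label{cor-split}
For all $t>0$,
$$\Big|\widetilde Z_P(t)-\sum_jW_j(t)\Big|\leq Ce^{-(3\ell/2)^2/t}.$$
\end{corollary}

\begin{proof}
Take $L=\sqrt t\,K$ in Lemma \ref{lem-split}. For any $L$ containing the origin, both sides of the identity in that lemma are bounded by $C(1+(\diam L)^2)$. Loops of diameter at least $9\ell/5$ form a closed set and have length at least $18\ell/5$. So, by \eqref{eq-FK} and \eqref{eq-LD}, $Z_P(t)$ differs from
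$$\frac1{4\pi t}\,\EE\,V(h-\sqrt t\,h_K)+\sum_jW_j(t)$$
by at most $Ce^{-(3\ell/2)^2/t}$. The first summand is a linear combination of $t^{-1}$, $t^{-1/2}$ and $1$. As the $W_j$ are exponentially small, it equals the sum of the explicit terms in \ref{F1}.
\end{proof}

\subsection{The contribution of a link}\label{sec-3.2}
Consider one link, now with length denoted by $\ell$ and exterior angles $\theta,\theta'\leq\theta_1$ at its rivets. Let $W(t)$ be its contribution.

\begin{proposition}\label{pro-link}
As $k\to+\infty$,
$$\int_0^\infty W(t)e^{-k^2t}\,\frac{dt}t=F_{\ell,\theta,\theta'}(k)+O(e^{-3\ell k}),$$
where
$$F_{\ell,\theta,\theta'}(k)=\int_0^\infty\!\!\int_0^\infty
R_\theta(\xi,\eta)R_{\theta'}(\xi,\eta)\,e^{-k\ell(\cosh\xi+\cosh\eta)}\,d\xi\,d\eta.$$
\end{proposition}

\begin{proof}
Take coordinates $(x,y)$ in which the link is $[0,\ell]\times\{0\}$ and its half-plane is $H=\{y>0\}$. The half-planes of the two adjacent links cut out in $H$ two sectors $A_1$ and $A_2$, with vertices $(0,0)$ and $(\ell,0)$ and apertures $\pi-\theta$ and $\pi-\theta'$. Let $L_i$ be the side of $A_i$ that is not on the axis, and let $B_i=H\setminus A_i$. Then $B_1\subset\{x\leq0\}$ and $B_2\subset\{x\geq\ell\}$, and $W(t)$ is the measure of the loops in $H$ that meet both $B_1$ and $B_2$.

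\smallskip
{\em Reduction to one round trip.} Record the successive visits of such a loop to $B_1$ and $B_2$, omitting repetitions. This gives an alternating word in the letters $1$ and $2$.

If the word has at least four letters, the first coordinate of the loop has cyclic variation at least $4\ell$ along some four times. This is a closed condition, invariant under translations. By \eqref{eq-LD} and the first assertion of Lemma \ref{lem-split}, these loops have measure at most $Ce^{-(3\ell/2)^2/t}$. By \eqref{eq-K0}, they contribute $O(e^{-3\ell k})$.

The words $12$ and $212$ correspond to the loops that hit $B_1$, afterwards hit $B_2$, and from that moment stay in $A_1$. The words $21$ and $121$ are described in the same way with the indices exchanged.

Let $p_i(t;z,z')$ be the Dirichlet heat kernel of $A_i$. Let $q_i(t;z,w)$, $w\in L_i$, be the joint density of the time and place at which Brownian motion from $z$ leaves $A_i$ through $L_i$. By the strong Markov property, the loops with word $12$ or $212$ have measure
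$$\int q_1(t_1;z,w)\,q_2(t_2;w,\zeta)\,p_1(t-t_1-t_2;\zeta,z)\,dz\,dw\,d\zeta\,dt_1\,dt_2,$$
where $z\in A_1$, $w\in L_1$, $\zeta\in L_2$ and $t_1+t_2<t$. All the functions are non-negative, and
$$\int_{A_1}p_1(s;\zeta,z)\,q_1(t_1;z,w)\,dz=q_1(s+t_1;\zeta,w).$$
So this measure equals
$$\int_{L_1}\int_{L_2}\int_0^t\tau\,q_1(\tau;\zeta,w)\,q_2(t-\tau;w,\zeta)\,d\tau\,d\zeta\,dw.$$
The other two words give the same integral with the factor $t-\tau$ in place of $\tau$. Add the two, divide by $t$ and integrate against $e^{-k^2t}dt$. Writing $\hat q_i=\int_0^\infty e^{-k^2t}q_i\,dt$, we obtain
$$I=\int_{L_1}\int_{L_2}\hat q_1(\zeta,w)\,\hat q_2(w,\zeta)\,d\zeta\,dw.$$
It remains to show that $I=F_{\ell,\theta,\theta'}(k)$.

\smallskip
{\em Computation of $I$.} The half-line $\Gamma=\{\ell/2\}\times(0,\infty)$, whose points we identify with their heights, cuts $H$ into two quadrants. Let $\Pi_1(w,y)$ be the density of the exit point through $\Gamma$ of Brownian motion started at $w$ in the left quadrant, weighted by $e^{-k^2\tau}$, where $\tau$ is the exit time. Define $\Pi_2$ in the same way for the right quadrant.

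A path in $H$ from $L_2$ to $L_1$ has to cross $\Gamma$. Hence $\hat q_1(\zeta,w)=\int\Pi_2(\zeta,y)\hat q_1(y,w)\,dy$, and similarly for $\hat q_2$. By Tonelli's theorem,
$$I=\int_0^\infty\!\!\int_0^\infty S_1(y,y')S_2(y',y)\,dy\,dy',\qquad
S_i(y,y')=\int_{L_i}\hat q_i(y,w)\,\Pi_i(w,y')\,dw.$$
Note that $\int S_i(y,y')\,dy'\leq1$.

The functions
\begin{equation}\label{eq-waves}
e_\xi^{\pm}(x,y)=e^{\pm kx\cosh\xi}\sin(ky\sinh\xi)
\end{equation}
solve $\Delta u=k^2u$ and vanish on the axis, and $e^+_\xi$ is bounded on the left quadrant. Therefore
$$\int_0^\infty\Pi_1(w,y')\sin(ky'\sinh\xi)\,dy'=e^{-\frac12k\ell\cosh\xi}\,e^+_\xi(w).$$
Put $E(\xi,\eta)=e^{-\frac12k\ell(\cosh\xi+\cosh\eta)}$. Lemma \ref{leA-1} now gives
$$\int_0^\infty S_1(y,y')\sin(ky'\sinh\xi)\,dy'=\int_0^\infty R_\theta(\xi,\eta)E(\xi,\eta)\sin(ky\sinh\eta)\,d\eta.$$
Set $p=k\sinh\xi$ and $p'=k\sinh\eta$. By sine inversion,
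$$S_1(y,y')=\frac2\pi\int_0^\infty\!\!\int_0^\infty
\frac{R_\theta(\xi,\eta)E(\xi,\eta)}{k\cosh\eta}\,\sin p'y\,\sin py'\,dp\,dp'.$$
By the reflection in $\Gamma$, the same formula holds for $S_2$ with $\theta'$ in place of $\theta$. The fractions are square integrable in $(p,p')$. Plancherel's theorem and the symmetry of $R_{\theta'}$ and $E$ yield
$$I=\int_0^\infty\!\!\int_0^\infty\frac{R_\theta E}{k\cosh\eta}\cdot\frac{R_{\theta'}E}{k\cosh\xi}\,dp\,dp'
=\int_0^\infty\!\!\int_0^\infty R_\theta R_{\theta'}E^2\,d\xi\,d\eta,$$
which is $F_{\ell,\theta,\theta'}(k)$.
\end{proof}

\subsection{The label of a link}\label{sec-3.3}
We now invert the Laplace transform.

\begin{lemma}\label{lem-label}
One has $F_{\ell,\theta,\theta'}(k)=\int_0^\infty f_{\ell,\theta,\theta'}(\sigma)e^{-k\sigma}d\sigma$, where $f_{\ell,\theta,\theta'}$ is bounded, continuous, zero on $[0,2\ell]$ and smooth on $[2\ell,\infty)$. At $\sigma=2\ell$ its second derivative has the jump
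$$J_2=\frac{2\,m_2(\theta)m_2(\theta')}{\pi\ell^3}>0,$$
and its third derivative has the jump
$$J_3=-\frac{J_2}{\ell}\Big(\frac54+b(\theta)+b(\theta')\Big).$$
\end{lemma}

\begin{proof}
Substitute $u=\sqrt2\sinh(\xi/2)$ and $v=\sqrt2\sinh(\eta/2)$. Then $\cosh\xi=1+u^2$ and $d\xi=2\,du/\sqrt{2+u^2}$, and likewise for $\eta$. Thus
$$F_{\ell,\theta,\theta'}(k)=\int_0^\infty\!\!\int_0^\infty\Psi(u,v)\,e^{-k\ell(2+u^2+v^2)}du\,dv,\qquad
\Psi=\frac{4R_\theta R_{\theta'}}{\sqrt{(2+u^2)(2+v^2)}}.$$
The function $\Psi$ is bounded and smooth on $\RR^2$, and even in each variable. In polar coordinates we get
$$F_{\ell,\theta,\theta'}(k)=\int_0^\infty\varphi(s)e^{-k\ell(2+s)}ds,\qquad
\varphi(s)=\frac12\int_0^{\pi/2}\Psi(\sqrt s\cos\omega,\sqrt s\sin\omega)\,d\omega.$$
As $\varphi$ is a smooth even function of $\sqrt s$, it is smooth on $[0,\infty)$. It is also bounded.

From \eqref{eq-R},
$$R_\theta(\xi,\eta)=\frac2\pi\,m_2(\theta)\,\xi\eta\Big(1-\frac{b(\theta)}6(\xi^2+\eta^2)+O(\xi^4+\eta^4)\Big).$$
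Moreover $\xi^2=2u^2(1-u^2/6+O(u^4))$. Writing $M=m_2(\theta)m_2(\theta')$ and $N=\frac5{12}+\frac13(b(\theta)+b(\theta'))$, we obtain
$$\Psi(u,v)=\frac{32M}{\pi^2}\,u^2v^2\big(1-N(u^2+v^2)+O(u^4+v^4)\big).$$
Hence
$$\varphi(s)=\frac M\pi\,s^2\big(1-Ns+O(s^2)\big).$$
It suffices to take $f_{\ell,\theta,\theta'}(\sigma)=\ell^{-1}\varphi(\sigma/\ell-2)$ for $\sigma\geq2\ell$.
\end{proof}

By the choice of $\theta_1$, the three numbers $2\ell$, $J_2$ and $J_3$ determine the length of the link and the unordered pair of angles at its rivets.

\subsection{Reassembling the chain}\label{sec-3.4}

\begin{proposition}\label{pro-poly}
Let $P$ be a marked polygon. Every polygon $Q$ with the same spectrum is congruent to $P$.
\end{proposition}

\begin{proof}
Denote by $\ell_i,\theta_i$ the lengths and angles of $P$, and by $\ell'_j,\theta'_j$ those of $Q$. (In this proof the subscripts of the angles refer to rivets, and we write $\theta_{\rm small}$ and $\theta_{\rm max}$ for the constants $\theta_0$ and $\theta_1$ of \eqref{eq-theta0}.) By \ref{F1}, the two polygons have the same perimeter and the same constant term, and $\widetilde Z_P=\widetilde Z_Q$. In particular, for every $j$,
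$$\frac{\theta_j'^2}{\pi}\leq\sum_i\frac{\theta_i^2}{\pi-\theta_i}\leq\frac{2\pi\theta_{\rm small}}{\pi-\theta_{\rm small}}.$$
So $\theta'_j\leq\theta_{\rm max}$ by \eqref{eq-theta0}, and the preceding subsections apply to $Q$ as well as to $P$.

Let $\ell$ be the smallest length of a link of $P$ or $Q$, and set
$$f_P=\sum_if_{\ell_i,\theta_{i-1},\theta_i},\qquad f_Q=\sum_jf_{\ell'_j,\theta'_{j-1},\theta'_j}.$$
By Corollary \ref{cor-split}, \eqref{eq-K0}, Proposition \ref{pro-link} and Lemma \ref{lem-label},
$$\int_0^\infty\widetilde Z_P(t)e^{-k^2t}\,\frac{dt}t=\int_0^\infty f_P(\sigma)e^{-k\sigma}d\sigma+O(e^{-3\ell k}),$$
and the same holds for $Q$. It follows from \ref{F3} that
$$f_P=f_Q\quad\text{on }[0,3\ell].$$

All the jumps $J_2$ are positive, so they cannot cancel. Hence the points where $f_P$ fails to be $C^2$ are exactly the numbers $2\ell_i$, and similarly for $Q$. Consequently $P$ and $Q$ have the same set of link lengths below $3\ell/2$. In particular $\ell$ is the length of the shortest link of $P$. By \ref{mk-a}, every $\ell_i$ is less than $3\ell/2$, and so it is the length of some link of $Q$.

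The $\ell_i$ are pairwise different and their sum is the perimeter of $Q$. Therefore $Q$ has exactly one link of length $\ell_i$ for each $i$, and no other link. Call it $E_i$. Comparing the jumps of the second and third derivatives at $2\ell_i$, we find that the exterior angles of $Q$ at the ends of $E_i$ are $\theta_{i-1}$ and $\theta_i$, in some order.

Two consecutive links of $Q$ share a rivet, so their pairs of angles have a common value. By \ref{mk-b}, the pair $\{\theta_{i-1},\theta_i\}$ meets only those of $E_{i-1}$ and $E_{i+1}$, in $\theta_{i-1}$ and $\theta_i$ respectively. Thus the neighbours of $E_i$ are $E_{i-1}$ and $E_{i+1}$, and the exterior angle between $E_i$ and $E_{i+1}$ is $\theta_i$. Up to orientation, $P$ and $Q$ have the same cyclic sequence of lengths and angles, so they are congruent.
\end{proof}

\section{The general case}\label{sec-4}

We first reduce an arbitrary convex competitor to a polygon, and then pass from marked polygons to a residual set.

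Fix a domain $\Omega$. For a compact convex set $L$ containing the origin, put
$$D(L)=|\Omega\ominus3L|-3|\Omega\ominus2L|+3|\Omega\ominus L|-|\Omega|.$$
This is a continuous function of $L$, bounded in absolute value by $4|\Omega|$.

\begin{lemma}\label{lem-third}
If $\Omega\ominus3L$ is not empty, then $D(L)\geq0$.
\end{lemma}

\begin{proof}
Exhausting $\Omega$ by an increasing sequence of polygons, we may assume that it is a polygon. For $0\leq s\leq3$ let $A(s)=|\Omega\ominus sL|$, and let $N(s)$ be the set of normals of the sides of $\Omega\ominus sL$. Since
$$\Omega\ominus(s+s')L=(\Omega\ominus sL)\ominus s'L,$$
the finite set $N(s)$ can only decrease as $s$ grows.

On an interval where $N(s)$ is constant, $A(s)=V(h-sh_L)$, the form $V$ being that of the normals in $N(s)$. There $-A'(s)$ is the sum of the lengths of the sides, weighted by the corresponding values of $h_L$. This expression is continuous when a side disappears. Moreover $A''(s)=2V(h_L)$ is twice the area of the polygon circumscribed about $L$ with normals in $N(s)$, which does not decrease when normals are removed. Thus $A'$ is convex, and
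\begin{equation}\label{eq-third}
D(L)=\int_0^1\big(A'(s+2)-2A'(s+1)+A'(s)\big)\,ds\geq0.
\end{equation}
\end{proof}

\begin{lemma}\label{lem-segment}
Assume that $\Omega$ is not a polygon and contains a disc of radius $3\varepsilon$. Then there is a vector $v$ of length $\varepsilon$ such that $D([0,v])>0$.
\end{lemma}

\begin{proof}
Suppose that $D([0,v])=0$ whenever $|v|=\varepsilon$. Take such a vector $v$ that is not parallel to any segment of $\partial\Omega$; this excludes countably many directions. Let $\chi(y)$ be the length of the chord of $\Omega$ parallel to $v$ with transverse coordinate $y$. The function $\chi$ is concave, vanishes at the ends of its interval of definition, and has maximum greater than $3\varepsilon$.

For $0\leq s\leq3$ write $\{\chi>s\varepsilon\}=(y_-(s),y_+(s))$. Then $y_-$ is convex and $y_+$ is concave. With $L=[0,v]$ we have
$$A(s)=\int\max(\chi(y)-s\varepsilon,0)\,dy,\qquad A'(s)=\varepsilon\,(y_-(s)-y_+(s)).$$
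As $A'$ is convex and the integral in \eqref{eq-third} vanishes, $A'$ is affine on $[0,3]$. Hence $y_-$ and $y_+$ are affine. This means that $\chi$ is affine from each end of its interval until it reaches the value $3\varepsilon$.

Now $\chi$ is the sum of two concave functions, which describe the two arcs of $\partial\Omega$. So both of them are affine there. Consequently each of the two points where a line parallel to $v$ supports $\Omega$ is the common end of two segments of $\partial\Omega$, whose other ends are at distance $3\varepsilon$. One of these segments has length at least $3\varepsilon/2$.

The curve $\partial\Omega$ contains only finitely many maximal segments of that size. So, for a dense set of directions, $\Omega$ has the same support function as a fixed finite set. Therefore $\Omega$ is a polygon, a contradiction.
\end{proof}

\begin{proposition}\label{pro-convex}
A convex domain with the same spectrum as a polygon is a polygon.
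\end{proposition}

\begin{proof}
Let $\Omega$ be such a domain and set $g(s)=\EE|\Omega\ominus sK|$. By \eqref{eq-FK} and \ref{F1}, $g(s)$ is a polynomial of degree at most two with constant term $|\Omega|$, plus $O(e^{-c/s^2})$. A third difference kills the polynomial. So there is $c_1>0$ with
\begin{equation}\label{eq-small}
\EE\,D(\sqrt t\,K)=O(e^{-c_1/t})\qquad\text{as }t\to0.
\end{equation}
By Lemma \ref{lem-third}, $D(\sqrt t\,K)$ can be negative only if $3\sqrt t\,\diam K$ is at least the inradius of $\Omega$. By \ref{F2} this event has probability $O(e^{-c_2/t})$ for some $c_2>0$.

Assume that $\Omega$ is not a polygon. Choose $\varepsilon$ so small that $2\varepsilon^2<\min(c_1,c_2)$ and Lemma \ref{lem-segment} applies, and let $v$ be the vector it provides. By continuity there is $\delta>0$ such that $D\geq\delta$ on the convex hulls of all loops uniformly close to the one that goes from $0$ to $v$ and back at constant speed. This loop has rate $\varepsilon^2$. The lower bound in \ref{F2} gives, for small $t$,
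$$\EE\,D(\sqrt t\,K)\geq\delta e^{-2\varepsilon^2/t}-Ce^{-c_2/t},$$
which contradicts \eqref{eq-small}.
\end{proof}

Propositions \ref{pro-poly} and \ref{pro-convex} together prove {\em Theorem \ref{polyth}}. Theorem \ref{mainth} follows from it and from the next two lemmas.

\begin{lemma}\label{lem-dense}
Marked polygons are dense in $\K$.
\end{lemma}

\begin{proof}
It is enough to approximate a domain whose boundary is smooth with positive curvature. Take $n$ points on this boundary, equally spaced by arc length. As $n\to\infty$, the polygon they span converges to the domain, its exterior angles tend uniformly to zero, and the ratio between its longest and shortest sides tends to one.

For large $n$, the inequalities required in \ref{mk-a} and \ref{mk-b} are thus strict, and they survive small displacements of the vertices. An equality between two lengths, or between two angles, is a closed condition. It can be destroyed by moving slightly a vertex that affects only one of the two quantities. Hence an arbitrarily small displacement removes all these equalities.
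\end{proof}

\begin{lemma}\label{lem-Gdelta}
The audible domains form a $G_\delta$ subset of $\K$.
\end{lemma}

\begin{proof}
Let $\delta(\Omega,\Omega')$ be the infimum of the Hausdorff distances between $\Omega$ and the congruent copies of $\Omega'$. It is continuous, and it vanishes only for congruent domains. Let $\mathcal B_n$ be the set of those $\Omega\in\K$ for which some $\Omega'\in\K$ has the same spectrum and satisfies $\delta(\Omega,\Omega')\geq1/n$. The audible domains form the complement of $\bigcup\mathcal B_n$, so it suffices to show that $\mathcal B_n$ is closed.

Each eigenvalue is continuous on $\K$. Indeed, if $\Omega_i\to\Omega$, $0\in\Omega$ and $0<\varepsilon<1$, then $(1-\varepsilon)\Omega\subset\Omega_i\subset(1+\varepsilon)\Omega$ for large $i$, and one applies monotonicity and scaling.

Now let $\Omega_i\in\mathcal B_n$ converge to $\Omega\in\K$, and choose partners $\Omega'_i$. A domain of width $w$ has $\lambda_1\geq\pi^2/w^2$, so the widths of the $\Omega'_i$ are bounded away from zero. Their areas equal those of the $\Omega_i$, hence converge to $|\Omega|>0$. The area of a convex domain is at least half the product of its width and its diameter, so the diameters of the $\Omega'_i$ are bounded.

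By the Blaschke selection theorem, after translations a subsequence of the $\Omega'_i$ converges to some $\Omega'\in\K$. This domain has the spectrum of $\Omega$, and $\delta(\Omega,\Omega')\geq1/n$. Thus $\Omega\in\mathcal B_n$.
\end{proof}

\section{Examples}\label{sec-5}

\begin{example}\label{exaCirc}
Let $n$ be odd. Divide the unit circle into consecutive arcs $a_1,\dots,a_n$ with lengths proportional to $3n+1,3n+2,\dots,4n$, and let $P_n$ be the inscribed polygon.

Its links have lengths $2\sin(a_j/2)$. These are pairwise different and their ratios are less than $4/3$. Its exterior angles $(a_j+a_{j+1})/2$ are proportional to the odd numbers $6n+2j+1$, $1\leq j<n$, and to the even number $7n+1$. So they are pairwise different too, and they tend to zero with $1/n$. Therefore $P_n$ is audible for every large odd $n$.
\end{example}

\begin{example}\label{exaOpen}
If the inequality in \ref{mk-b} is strict for a marked $n$-gon, then all the nearby $n$-gons are marked. So, for every large $n$, the space of $n$-gons up to congruence, which has dimension $2n-3$, contains a non-empty open set of audible polygons. By the proof of Lemma \ref{lem-dense}, the union of these open sets is dense in $\K$.
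\end{example}

\section{Appendix}\label{sec-A}

Here we prove the two facts about the kernel \eqref{eq-R} that were used above. We write $(r,\phi)$ for polar coordinates, $K_\nu$ and $I_\nu$ for the modified Bessel functions, and $e^\pm_\xi$ for the functions \eqref{eq-waves}.

\begin{lemma}\label{leA-1}
Let $k>0$, $0<\theta<\pi/2$ and $A=\{0<\phi<\pi-\theta\}$. Let $\tau$ be the exit time from $A$ of Brownian motion $X$. Then, for every $z=(x,y)\in A$ with $x>0$,
$$\EE_z\big[e^{-k^2\tau}e^+_\xi(X_\tau)\big]=\int_0^\infty R_\theta(\xi,\eta)\,e^-_\eta(z)\,d\eta.$$
\end{lemma}

\begin{proof}
Shifting the contour in $2K_{i\mu}(a)=\int_\RR e^{-a\cosh\eta+i\mu\eta}d\eta$, one gets
$$\int_\RR e^{-kr\cosh(\eta+i\phi)}e^{i\mu\eta}\,d\eta=2K_{i\mu}(kr)e^{\mu\phi},\qquad|\phi|<\pi/2.$$
This has two consequences. For $\mu\geq0$ and $0<\delta<\pi/2$,
\begin{equation}\label{eq-Kbound}
|K_{i\mu}(kr)|\leq e^{-\delta\mu}K_0(kr\cos\delta).
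\end{equation}
Taking the odd part in $\phi$,
\begin{equation}\label{eq-sine}
\int_0^\infty e^-_\eta(r,\phi)\sin\mu\eta\,d\eta=K_{i\mu}(kr)\sinh\mu\phi,\qquad|\phi|<\pi/2.
\end{equation}

For $r>0$ and $0\leq\phi\leq\pi-\theta$, define
$$u(r,\phi)=\frac2\pi\int_0^\infty\rho_\theta(\mu)\sin\mu\xi\;K_{i\mu}(kr)\sinh\mu\phi\,d\mu.$$
Since $\rho_\theta(\mu)\sinh\mu\phi\leq\sinh\theta\mu$, the bound \eqref{eq-Kbound} with $\theta<\delta<\pi/2$ shows that this integral converges locally uniformly and that $|u|\leq CK_0(kr\cos\delta)$. The integrand solves $\Delta u=k^2u$, hence so does $u$.

Clearly $u=0$ for $\phi=0$. For $\phi=\pi-\theta$, sine inversion in \eqref{eq-sine} gives
$$u(r,\pi-\theta)=\frac2\pi\int_0^\infty K_{i\mu}(kr)\sinh\theta\mu\,\sin\mu\xi\,d\mu
=e^-_\xi(r,\theta)=e^+_\xi(r,\pi-\theta).$$
Thus $u=e^+_\xi$ on $\partial A$ away from the vertex.

The expectation in the statement is a bounded solution with the same boundary values. Its difference with $u$ is bounded for $r\geq1$ and is $O(|\log r|)$ as $r\to0$. The function
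$$K_{1/2}(kr)\cos\Big(\frac\phi2-\frac{\pi-\theta}4\Big)+I_0(kr)$$
is a positive solution on $A$ that grows faster at both ends. By the maximum principle, every positive multiple of it dominates the absolute value of the difference. So the expectation equals $u$.

Finally, for $\phi<\pi/2$, insert \eqref{eq-sine} in the definition of $u$ and exchange the integrals.
\end{proof}

\begin{lemma}\label{leA-2}
For all sufficiently small $\theta,\theta'>0$, the numbers $m_2(\theta)m_2(\theta')$ and $b(\theta)+b(\theta')$ determine the unordered pair $\{\theta,\theta'\}$.
\end{lemma}

\begin{proof}
The functions $m_2$ and $m_4$ extend analytically across $\theta=0$. The Taylor expansion of $\rho_\theta$ in $\theta$ begins with
$$\theta\,\frac{\mu}{\sinh\pi\mu}+\theta^2\,\frac{\mu^2\cosh\pi\mu}{\sinh^2\pi\mu}.$$
Let $c_n=\int_0^\infty\mu^{n+1}(\sinh\pi\mu)^{-1}d\mu$. An integration by parts gives, for $n=2,4$,
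$$m_n(\theta)=c_n\theta\Big(1+\frac{n+2}{\pi}\,\theta+O(\theta^2)\Big).$$
Hence
$$b(\theta)=\frac{c_4}{c_2}\Big(1+\frac2\pi\,\theta+O(\theta^2)\Big).$$
So $q=m_2(\theta)$ is an analytic coordinate near $0$, and $b=B(q)$ with $B'(0)>0$.

The second derivative of $G(x)=B(e^x)$ is $qB'(q)+q^2B''(q)$, where $q=e^x$. It is positive for small $q$, so $G$ is strictly convex on a half-line $(-\infty,x_0]$. Put $x=\log m_2(\theta)$ and $x'=\log m_2(\theta')$. The data are $x+x'$ and $G(x)+G(x')$. When $x+x'$ is fixed, the second number is a strictly increasing function of $|x-x'|$. Therefore the data determine $\{x,x'\}$, and with it $\{\theta,\theta'\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} M.~van den Berg and S.~Srisatkunarajah, {\em Heat equation for a region in $\RR^2$ with a polygonal boundary}, J. London Math. Soc. (2) {\bf 37} (1988), 119--127.

\bibitem{DH} K.~Datchev and H.~Hezari, {\em Inverse problems in spectral geometry}, in: Inverse problems and applications: Inside Out II, MSRI Publ. {\bf 60}, Cambridge Univ. Press, 2013.

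\bibitem{DZ} A.~Dembo and O.~Zeitouni, {\em Large deviations techniques and applications}, 2nd ed., Springer, 1998.

\bibitem{DB} J.~Dub\'edat, {\em SLE and the free field: partition functions and couplings}, J. Amer. Math. Soc. {\bf 22} (2009), 995--1054.

\bibitem{DU} C.~Durso, {\em On the inverse spectral problem for polygonal domains}, Ph.D. thesis, MIT, 1988.

\bibitem{EG} A.~Enciso and J.~G\'omez-Serrano, {\em Spectral determination of semi-regular polygons}, J. Differential Geom. {\bf 122} (2022), 399--419.

\bibitem{GO} A.~Goldman, {\em Le spectre de certaines mosa\"{\i}ques poissoniennes du plan et l'enveloppe convexe du pont brownien}, Probab. Theory Related Fields {\bf 105} (1996), 57--83.

\bibitem{GW} C.~Gordon and D.~Webb, {\em Isospectral convex domains in Euclidean space}, Math. Res. Lett. {\bf 1} (1994), 539--545.

\bibitem{GWW} C.~Gordon, D.~Webb and S.~Wolpert, {\em Isospectral plane domains and surfaces via Riemannian orbifolds}, Invent. Math. {\bf 110} (1992), 1--22.

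\bibitem{GM} D.~Grieser and S.~Maronna, {\em Hearing the shape of a triangle}, Notices Amer. Math. Soc. {\bf 60} (2013), 1440--1447.

\bibitem{GR} P.~M.~Gruber, {\em Die meisten konvexen K\"orper sind glatt, aber nicht zu glatt}, Math. Ann. {\bf 229} (1977), 259--266.

\bibitem{HLR} H.~Hezari, Z.~Lu and J.~Rowlett, {\em The Dirichlet isospectral problem for trapezoids}, J. Math. Phys. {\bf 62} (2021), 051511.

\bibitem{HZ} H.~Hezari and S.~Zelditch, {\em One can hear the shape of ellipses of small eccentricity}, Ann. of Math. (2) {\bf 196} (2022), 1083--1134.

\bibitem{HI} L.~Hillairet, {\em Contribution of periodic diffractive geodesics}, J. Funct. Anal. {\bf 226} (2005), 48--89.

\bibitem{KA} M.~Kac, {\em Can one hear the shape of a drum?}, Amer. Math. Monthly {\bf 73} (1966), no.~4, part II, 1--23.

\bibitem{KL} V.~Klee, {\em Some new results on smoothness and rotundity in normed linear spaces}, Math. Ann. {\bf 139} (1959), 51--63.

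\bibitem{MR} M.~F.~Maghrebi, S.~J.~Rahi, T.~Emig, N.~Graham, R.~L.~Jaffe and M.~Kardar, {\em Analytical results on Casimir forces for conductors with edges and tips}, Proc. Natl. Acad. Sci. USA {\bf 108} (2011), 6867--6871.

\bibitem{MA} G.~Matheron, {\em La formule de Steiner pour les \'erosions}, J. Appl. Probab. {\bf 15} (1978), 126--135.

\bibitem{SC} R.~Schneider, {\em Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge Univ. Press, 2014.

\bibitem{SI} B.~Simon, {\em A new approach to inverse spectral theory, I. Fundamental formalism}, Ann. of Math. (2) {\bf 150} (1999), 1029--1057.

\bibitem{TV} F.~J.~Turiel and A.~Viruel, {\em Finite groups of diffeomorphisms are topologically determined by a vector field}, arXiv:1811.05840.

\bibitem{WA} K.~Watanabe, {\em Plane domains which are spectrally determined}, Ann. Global Anal. Geom. {\bf 18} (2000), 447--475.

\bibitem{WO1} S.~Wolpert, {\em The eigenvalue spectrum as moduli for flat tori}, Trans. Amer. Math. Soc. {\bf 244} (1978), 313--321.

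\bibitem{WO2} S.~Wolpert, {\em The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. (2) {\bf 109} (1979), 323--351.

\bibitem{ZE} S.~Zelditch, {\em Inverse spectral problem for analytic domains, II: $\mathbb Z_2$-symmetric domains}, Ann. of Math. (2) {\bf 170} (2009), 205--269.

\end{thebibliography}

\end{document}
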